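\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}[section]
\numberwithin{equation}{section}

\title[The Pucci--Serrin conjecture with the sharp threshold]{The Pucci--Serrin conjecture on critical dimensions for polyharmonic operators, with the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pucci and Serrin [J. Math. Pures Appl. {\bf 69}:55--83, 1990] studied the radial solutions of
$$(-\Delta)^k u=\lambda u+|u|^{4k/(n-2k)}u\ \hbox{ in }B,\qquad u\in H^k_0(B),$$
where $B$ is the unit ball of $\R^n$ and $n>2k$. They conjectured that non-trivial radial solutions are absent for all small $\lambda>0$ exactly when $n<4k$. We prove this for every $k$, with no assumption on the sign or the energy of the solutions. We also find the exact threshold: it is the value of $\lambda$ at which the regular part of the Green function of $(-\Delta)^k-\lambda$ vanishes at the centre of $B$. Finally, a multi-bump analysis shows that sign-changing radial solutions exist for arbitrarily small $\lambda>0$ if and only if $n>6k$.
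\end{abstract}

\maketitle

\section{Introduction and main results}

For integers $k\geq1$ and $n>2k$, let $\mu:=(n-2k)/2$ and $p:=(n+2k)/(n-2k)$. The Sobolev inequality of order $k$ reads
$$\int_{\R^n}u\,(-\Delta)^ku\,dx\geq K_0\,\|u\|_{p+1}^2\quad\text{for all }u\in C_c^\infty(\R^n).$$
For the best constant $K_0$, equality holds for the functions
\begin{equation}\label{bubble}
U_\eta(x):=c_{n,k}\,\eta^{\mu}\left(\eta^2+|x|^2\right)^{-\mu},\qquad\eta>0,
\end{equation}
normalised so that $(-\Delta)^kU_\eta=U_\eta^p$ (see Lieb \cite{Lieb}). The associated Brezis--Nirenberg problem in the unit ball $B\subset\R^n$ is
\begin{equation}\label{Eq0}
\left\{\begin{aligned}
&(-\Delta)^ku=\lambda u+|u|^{p-1}u&&\text{in }B,\\
&u=\partial_ru=\dots=\partial_r^{k-1}u=0&&\text{on }\partial B.
\end{aligned}\right.
\end{equation}
Its weak solutions belong to $C^{2k}(\overline B)$. We write $\lambda_1<\lambda_2<\dots$ for the radial Dirichlet eigenvalues of $(-\Delta)^k$ in $B$. By Boggio's theorem the Dirichlet Green function of $B$ is positive, so $\lambda_1$ is the least of all the Dirichlet eigenvalues and has a positive eigenfunction. These facts can be found in Gazzola--Grunau--Sweers \cite{GGS}.

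For $k=1$, Brezis--Nirenberg \cite{BN} discovered that dimension three is exceptional. Positive solutions exist for all $\lambda\in(0,\lambda_1)$ if $n\geq4$, but if $n=3$ there is no non-trivial radial solution for $\lambda\leq\pi^2/4$. Pucci--Serrin \cite{PS} called a dimension $n$ {\em critical} if there is $\Lambda>0$ such that \eqref{Eq0} has no non-trivial radial solution for $\lambda\leq\Lambda$. They made the following conjecture: {\em the critical dimensions are precisely $n=2k+1,\dots,4k-1$.} The dimensions $n\geq4k$ are known not to be critical:

\begin{theorem}[Grunau \cite{Gr1}]\label{thm:G}
If $n\geq4k$, then \eqref{Eq0} has a positive radial solution for every $\lambda\in(0,\lambda_1)$.
\end{theorem}

The results known to us on the other half of the conjecture are of three kinds.

$\bullet$ {\bf Special dimensions.} Pucci--Serrin \cite{PS} treated $n=2k+1$, as well as $k=2$. Bernis--Grunau \cite{BG} reached $n\leq2k+5$ for $k\geq 3$ by weighted identities.

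$\bullet$ {\bf Positive solutions.} Grunau \cite{Gr2} excluded positive radial solutions for small $\lambda$ whenever $2k<n<4k$.

$\bullet$ {\bf Bounded energy.} In the same dimensions, Robert \cite{Ro} excluded non-trivial radial solutions with energy below a given bound, for $\lambda$ small in terms of that bound.

\smallskip
We remove all three restrictions.

\begin{theorem}\label{Th0}
The Pucci--Serrin conjecture is true for every $k\geq1$.
\end{theorem}

Theorem~\ref{Th0} follows from Theorem~\ref{thm:G} and a sharp statement. For $2k<n<4k$ and $0\leq\lambda<\lambda_1$, a positive multiple $G_\lambda$ of the Dirichlet Green function of $(-\Delta)^k-\lambda$ with pole at $0$ satisfies
\begin{equation}\label{mass}
G_\lambda(x)=|x|^{2k-n}+m(\lambda)+o(1)\quad\text{as }x\to0.
\end{equation}
The function $m$ has exactly one zero in $(0,\lambda_1)$ (see Lemma~\ref{lem:mass}). We denote it by $\lambda_*$.

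\begin{theorem}\label{Th1}
Let $2k<n<4k$.
\begin{itemize}
\item[{\rm(i)}] If $\lambda\leq\lambda_*$, then \eqref{Eq0} has no non-trivial radial solution.
\item[{\rm(ii)}] Problem \eqref{Eq0} has a positive radial solution if and only if $\lambda_*<\lambda<\lambda_1$.
\end{itemize}
\end{theorem}

\begin{remark}
For $(k,n)=(1,3)$ we have $\lambda_*=\pi^2/4$. For $(k,n)=(2,5)$ we have $\lambda_*=x^4\approx373.3$, where $x$ is the least positive root of $x(1+\cos x\cosh x)=\sin x\cosh x+\cos x\sinh x$. When $\lambda\geq0$, all positive solutions of \eqref{Eq0} are radial by Berchio--Gazzola--Weth \cite{BGW}.
\end{remark}

The existence part of Theorem~\ref{Th1} is a test function argument in the line of \cite{BN,EFJ,Gr1}. The new part is non-existence all the way up to $\lambda_*$. We know of no $k\geq2$ for which the gap between existence and non-existence had been closed, even for positive solutions.

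Sign-changing solutions have their own critical range. By a {\em node} of a radial function we mean a zero in $r\in(0,1)$.

\begin{theorem}\label{Th2}
Let $n\geq 4k$.
\begin{itemize}
\item[{\rm(i)}] If $n\leq6k$, then there is $\lambda_0>0$ such that \eqref{Eq0} has no sign-changing radial solution for $\lambda<\lambda_0$.
\item[{\rm(ii)}] If $n>6k$ and $N\geq0$, then \eqref{Eq0} has a radial solution with exactly $N$ nodes if and only if $0<\lambda<\lambda_{N+1}$.
\end{itemize}
\end{theorem}

For $k=1$, this dichotomy is due to Atkinson--Brezis--Peletier \cite{ABP} and Cerami--Solimini--Struwe \cite{CSS}.

Our starting point is the construction of multi-bump solutions of a second order Hardy--Sobolev equation by C\^irstea--Robert--V\'etois \cite{CRV}, which builds on Chen--Lin \cite{CL}. They parametrise the regular radial solutions by $u(0)$, pass to Emden--Fowler variables, and use a monotone Pohozaev function in two ways. It gives a uniform bound that does not involve the energy. It also bounds the length of the neck that follows a bump, so that a slowly decaying perturbation forces one bump after another. Theorem~\ref{Th2} rests on this mechanism. Here the perturbation decays at the rate $2k$ and a bump at the rate $\mu$, and the condition $2k<\mu$ is $n>6k$.

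For $k\geq2$ there are two obstacles. First, $u(0)$ does not determine a radial solution, and a sign-changing solution does not solve a Dirichlet problem in its innermost nodal ball. We show that $u(0)$ and $k-1$ of the $k$ boundary conditions do determine the solution. By varying the radius with $u(0)$ fixed, we then obtain a positive solution from any non-trivial one. The tool is a count of sign changes, which is classical for two-term equations and cyclic systems (Elias \cite{El}, Mallet-Paret--Smith \cite{MS}). Related zero counts were used for polyharmonic problems by Dalmasso \cite{Da} and Lazzo--Schmidt \cite{LS}. The same count identifies our blow-up profiles. These could {\em a priori} change sign, so K\"onig's recent classification \cite{Ko} of the positive singular solutions would not suffice.

Second, we know of no higher order analogue of the weighted identity that gives $\pi^2/4$ in \cite{BN}. Instead, we compare positive solutions pointwise with $G_\lambda$. A Fourier estimate (Lemma~\ref{lem:F}) shows that the comparison holds for all $\lambda\leq\lambda_*$.

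\medskip\noindent{\em Structure of the paper.}
Sect.~\ref{S2} reduces Theorem~\ref{Th1}(i) to positive solutions. In Sect.~\ref{S3} we introduce the Pohozaev function, study $m$ and prove the uniform bound. Theorem~\ref{Th1} is proved in Sect.~\ref{S4} and Theorem~\ref{Th2} in Sect.~\ref{S5}. The Appendix contains the oscillation theory that we use.

\section{Reduction to positive solutions}\label{S2}

The aim of this section is the following result, valid for all $n>2k$.

\begin{proposition}\label{red}
Let $\lambda>0$. If \eqref{Eq0} has a non-trivial radial solution, then it has a positive radial solution with $\lambda$ replaced by some $\lambda'\in(0,\lambda]$.
\end{proposition}

\subsection{Emden--Fowler variables and sign changes}
We say that a function {\em vanishes to order $l$} at a point if its derivatives of order less than $l$ vanish there. Let
$$\mu_j:=\mu+2(j-1),\qquad P(\zeta):=\prod_{j=1}^k(\mu_j^2-\zeta^2)=\sum_{j=0}^kc_j(-\zeta^2)^j .$$
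All the $c_j$ are positive and $c_k=1$. We also write $P$ for the operator $P(\partial_t)$. The {\em transform} of a radial function $u$ is $v(t):=r^\mu u(r)$, where $t=\log r$. Testing on powers of $r$ gives $Pv=r^{\mu+2k}(-\Delta)^ku$. Thus the transform of a radial solution of \eqref{Eq0} vanishes to order $k$ at $t=0$ and satisfies
\begin{equation}\label{EF}
Pv=\lambda e^{2kt}v+|v|^{p-1}v\quad\text{on }(-\infty,0].
\end{equation}
We set $\vec v:=(v,v',\dots,v^{(2k-1)})$. If $u\in C^{2k}(\overline B)$, then as $t\to-\infty$,
\begin{equation}\label{reg}
\vec v=O(e^{\mu t}),\quad\text{and}\quad\vec v=o(e^{\mu t})\ \text{ if }u(0)=0.
\end{equation}

Let $\nu_1>\dots>\nu_{2k}$ be the roots of $P$, so that $\nu_k=\mu$ and $\nu_{k+1}=-\mu$. Define $D_0:=1$ and $D_j:=(\partial_t-\nu_j)D_{j-1}$. Then $D_{2k}=(-1)^kP$. At a point $t$ where none of $D_0w,\dots,D_{2k}w$ vanishes, let $\cN_w(t)$ be the number of sign changes in this list. The next lemma is proved in the Appendix.

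\begin{lemma}\label{lem:N}
Let $w\not\equiv0$ solve $Pw=qw$ on an interval, where $q$ is continuous and $q>0$ wherever $w\neq0$. Then the zeros of each $D_jw$ are isolated, and the following hold.
\begin{itemize}
\item[{\rm(a)}] $\cN_w$ has the parity of $k$ and is non-increasing. It drops at every interior multiple zero of $w$.
\item[{\rm(b)}] If $w$ vanishes to order $l$ at $\tau$, then $\cN_w\geq l$ to the left of $\tau$.
\item[{\rm(c)}] If $q$ is integrable near $-\infty$ and $\vec w=o(e^{\nu_{l+1}t})$ as $t\to-\infty$, then $\cN_w\leq l$.
\item[{\rm(d)}] If $q$ is integrable near $+\infty$ and $\vec w\to0$ as $t\to+\infty$, then $\cN_w\geq k$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:U}
Let $u\in C^{2k}(\overline B)$ be a non-trivial radial solution of $(-\Delta)^ku=Vu$, where $V\in C(\overline B)$ is radial and $V>0$ wherever $u\neq0$. Assume that $u$ vanishes to order $k-1$ at $r=1$. Then its transform satisfies $\cN_v\equiv k$. Moreover, $u(0)\neq0$, all nodes of $u$ are simple, and $u$ does not vanish to order $k+1$ at $r=1$.
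\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:N} with $q=e^{2kt}V(e^t)$. By (b), (c) and \eqref{reg}, we have $k-1\leq\cN_v\leq k$. Parity gives $\cN_v\equiv k$. The other three claims follow from (c), (a) and (b), respectively.
\end{proof}

The radial solutions of $(-\Delta)^kw=0$ in $B$ are the polynomials in $r^2$ of degree less than $k$. Hence, for radial $h\in C(\overline B)$, there is a unique radial $Th\in C^{2k}(\overline B)$ such that $(-\Delta)^kTh=h$, $Th(0)=0$ and $Th$ vanishes to order $k-1$ at $r=1$. It is obtained by $2k$ integrations, so $T$ is bounded from $C_{\rm rad}(\overline B)$ to $C^{2k}_{\rm rad}(\overline B)$ and compact on $C_{\rm rad}(\overline B)$. Lemma~\ref{lem:U} and the Fredholm alternative give, for continuous radial $V$,
\begin{equation}\label{inv}
w\mapsto w-T(Vw)\ \text{ is invertible on }C_{\rm rad}(\overline B)\ \text{ if }V>0\text{ or }V\equiv0.
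\end{equation}

\subsection{Proof of Proposition~\ref{red}}
Let $u$ be a non-trivial radial solution. By Lemma~\ref{lem:U}, we may assume that $\gamma:=u(0)>0$. Put $f(w):=\lambda w+|w|^{p-1}w$. For $\rho\in[0,1]$, consider the equation
\begin{equation}\label{hom}
w=\gamma(1-r^2)^{k-1}+\rho^{2k}\,Tf(w).
\end{equation}
It says that $(-\Delta)^kw=\rho^{2k}f(w)$, that $w(0)=\gamma$, and that $w$ vanishes to order $k-1$ at $r=1$. Since $f'>0$, \eqref{inv} shows that \eqref{hom} has at most one solution and that its linearisation is invertible.

Let $J$ be the set of $\rho\in[0,1]$ for which \eqref{hom} has a solution with
\begin{equation}\label{J}
w>0\ \text{ on }[0,1)\quad\text{and}\quad(-1)^{k-1}w^{(k-1)}(1)>0 .
\end{equation}
Then $0\in J$, and $J$ is open in $[0,1]$ by the implicit function theorem. For $\rho=1$ the only solution is $u$, and $u^{(k-1)}(1)=0$. So $1\notin J$, and $\rho_0:=\min([0,1]\setminus J)$ is well defined and positive.

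We claim that a solution satisfying \eqref{J} is non-increasing in $r$. Let $v$ be its transform. Then $(-1)^kD_{2k}v\geq0$, and by \eqref{reg},
$$D_{j-1}v(t)=\int_{-\infty}^te^{\nu_j(t-\tau)}D_jv(\tau)\,d\tau\quad\text{for }k<j\leq 2k.$$
Hence $(-1)^kD_kv\geq0$. With $s=r^2$, we have $D_kv=2^kr^{\mu+2k}\partial_s^kw$, so $(-\partial_s)^kw\geq0$. At $s=1$ we have $(-\partial_s)^jw\geq0$ for all $j<k$. Integrating repeatedly from $s=1$ gives $(-\partial_s)^jw\geq0$ on $(0,1]$ for all $j\leq k$. The case $j=1$ is the claim.

Therefore $0\leq w\leq\gamma$ for $\rho<\rho_0$. As $\rho\nearrow\rho_0$, a subsequence converges to a solution $w\geq0$ of \eqref{hom} with $\rho=\rho_0$. Its nodes are simple by Lemma~\ref{lem:U}, so $w>0$ on $[0,1)$. Since $\rho_0\notin J$, we must have $w^{(k-1)}(1)=0$. Then $\rho_0^\mu w$ is a positive solution of \eqref{Eq0} with $\lambda'=\lambda\rho_0^{2k}$. \qed

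\section{The Pohozaev function}\label{S3}

We define a quadratic form in $\vec v$ by
\begin{equation}\label{Q}
Q[v]:=-c_0v^2+\sum_{j=1}^kc_j\Big((v^{(j)})^2+2\sum_{l=1}^{j-1}(-1)^lv^{(j-l)}v^{(j+l)}\Big).
\end{equation}
Its derivative telescopes to $Q[v]'=-2v'Pv$. It follows that $Q[e^{\nu t}]=-P(\nu)e^{2\nu t}$, and that the coefficient of $\alpha\beta e^{(\nu+\nu')t}$ in $Q[\alpha e^{\nu't}+\beta e^{\nu t}]$ is $-2(\nu P(\nu')+\nu'P(\nu))/(\nu+\nu')$. Taking $\nu'=-\mu$ and letting $\nu\to\mu$, we get
\begin{equation}\label{kappa}
Q[\alpha e^{-\mu t}+\beta e^{\mu t}]=-\kappa\alpha\beta,\quad\text{where }\kappa:=4\mu^2\prod_{j=2}^k(\mu_j^2-\mu^2)>0.
\end{equation}
For a radial solution $u$ of \eqref{Eq0} with transform $v$, \eqref{EF} and \eqref{reg} yield
\begin{equation}\label{H}
\cH(t):=Q[v]+\lambda e^{2kt}v^2+\frac{2|v|^{p+1}}{p+1}=2k\lambda\int_{-\infty}^te^{2k\tau}v^2\,d\tau .
\end{equation}
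At $t=0$, this is the Pohozaev identity
\begin{equation}\label{Poh}
u^{(k)}(1)^2=2k\lambda\int_0^1u^2r^{n-1}dr .
\end{equation}
In particular, {\em there is no non-trivial radial solution for $\lambda\leq0$.} For $\lambda=0$ this uses Lemma~\ref{lem:U}, and it recovers a result of \cite{LS}.

\subsection{The threshold $\lambda_*$}
Let $n<4k$, that is, $\mu<k$. Then $|x|^{2k-n}\in L^2(B)$ and $H^{2k}(B)\subset C(\overline B)$. For $0\leq\lambda<\lambda_1$, we put $L_\lambda:=(-\Delta)^k-\lambda$ and $G_\lambda:=|x|^{2k-n}+h_\lambda$. Here $h_\lambda\in H^{2k}(B)$ solves $L_\lambda h_\lambda=\lambda|x|^{2k-n}$, with the boundary data that make $G_\lambda$ vanish to order $k$ at $r=1$. Then $L_\lambda G_\lambda=d\,\delta_0$ for a constant $d=d(n,k)>0$, and \eqref{mass} holds with $m(\lambda)=h_\lambda(0)$. The transform $g$ of $G_\lambda$ satisfies
\begin{equation}\label{gexp}
g=e^{-\mu t}+m(\lambda)e^{\mu t}+o(e^{\mu t})\quad\text{as }t\to-\infty .
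\end{equation}
This expansion can be differentiated, because $Pg=\lambda e^{2kt}g=o(e^{\mu t})$.

Let $B_\rho$ be the ball of radius $\rho$ about $0$. If the radial functions $\psi$ and $w$ vanish at $r=\rho$ to orders $k$ and $k-1$, respectively, and $L_\lambda w=0$ in $B_\rho$, then Green's formula reads
\begin{equation}\label{Green}
\int_{B_\rho}w\,L_\lambda\psi=-|\partial B_\rho|\,\psi^{(k)}(\rho)\,w^{(k-1)}(\rho).
\end{equation}
If $\psi$ has the singularity of $G_\lambda$ and $L_\lambda\psi=d\,\delta_0$, the left-hand side is $d\,w(0)$.

\begin{lemma}\label{lem:mass}
The function $m$ is continuous and strictly increasing on $[0,\lambda_1)$, with $m(0)<0$ and $m(\lambda)\to+\infty$ as $\lambda\to\lambda_1$. Moreover,
\begin{equation}\label{PohG}
G_\lambda^{(k)}(1)^2=-\kappa\,m(\lambda)+2k\lambda\int_0^1G_\lambda^2\,r^{n-1}dr .
\end{equation}
\end{lemma}

\begin{proof}
The function $Q[g]+\lambda e^{2kt}g^2$ has derivative $2k\lambda e^{2kt}g^2$. By \eqref{kappa} and \eqref{gexp}, it tends to $-\kappa m(\lambda)$ at $-\infty$. This proves \eqref{PohG}. Formula \eqref{Green} with $w=(1-r^2)^{k-1}$ gives $G_0^{(k)}(1)\neq0$, so $m(0)<0$.

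Testing $L_\lambda\partial_\lambda G_\lambda=G_\lambda$ with $G_\lambda$ gives $d\,m'(\lambda)=\int_BG_\lambda^2$. The first eigenfunction $\phi_1$ satisfies $(\lambda_1-\lambda)\int_BG_\lambda\phi_1=d\,\phi_1(0)\neq0$. Hence $m'(\lambda)\geq c(\lambda_1-\lambda)^{-2}$ for some $c>0$.
\end{proof}

\subsection{A bound independent of the energy}
The next result holds for all $n>2k$. It is the counterpart of the uniform estimate in \cite[Sect.~3]{CRV}. Since $Q[v]+c_0v^2$ has no sign for $k\geq2$, we use an average of \eqref{H}.

\begin{proposition}\label{unif}
For every $\Lambda>0$ there is $C_\Lambda>0$ such that the transform of any radial solution of \eqref{Eq0} with $0<\lambda\leq\Lambda$ satisfies $|\vec v|\leq C_\Lambda$ on $(-\infty,0]$.
\end{proposition}

\begin{proof}
Let $M:=\max|v|=|v(t_0)|$ and $\eta(t):=1/\cosh(\varepsilon(t-t_0))$. We multiply \eqref{Q} by $\eta$, integrate over $(-\infty,0)$, and integrate the term $\eta\, v^{(j-l)}v^{(j+l)}$ by parts $l$ times. Each boundary term contains a derivative of $v$ of order less than $k$, so it vanishes. All derivatives of $\eta$ are $O(\varepsilon\eta)$. Thus
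$$\int\eta\,Q[v]=-c_0\int\eta v^2+\sum_{j=1}^k\big((2j-1)c_j+O(\varepsilon)\big)\int\eta\,(v^{(j)})^2 .$$
We fix $\varepsilon=\varepsilon(n,k)$ small. Since $\cH\leq\Lambda M^2$ by \eqref{H}, we obtain
$$\int_{t_0-1}^{t_0}\big((v')^2+|v|^{p+1}\big)\,dt\leq CM^2,\qquad C=C(n,k,\Lambda).$$
The first term shows that $|v|\geq M/2$ on an interval of length $c(n,k,\Lambda)>0$ ending at $t_0$. The second term then bounds $M^{p-1}$. The derivatives are bounded by \eqref{EF} and interpolation.
\end{proof}

\section{Positive solutions}\label{S4}

In this section $2k<n<4k$, and we prove Theorem~\ref{Th1}. The main point is a comparison with $G_\lambda$.

\begin{proposition}\label{comp}
Let $0<\lambda\leq\lambda_*$. Let $u\in C^{2k}(\overline B)$ be radial, vanish to order $k$ at $r=1$, and satisfy $L_\lambda u>0$ in $B$. Then $\theta:=u^{(k)}(1)/G_\lambda^{(k)}(1)$ is positive and $0<u<\theta\,G_\lambda$ on $(0,1)$.
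\end{proposition}

\subsection{A Fourier estimate}
For $\varphi\in H^k(\R)$, we put $\|\varphi\|_P^2:=\sum_{j}c_j\int(\varphi^{(j)})^2$. Undoing the transform, we see that
\begin{equation}\label{Poinc}
\|\varphi\|_P^2\geq\lambda_1\int_{-\infty}^0e^{2kt}\varphi^2\,dt\quad\text{for all }\varphi\in H^k_0(-\infty,0).
\end{equation}

\begin{lemma}\label{lem:F}
Let $k\geq2$ and $\sigma>0$. Let $Z\not\equiv0$ be a smooth radial solution of $(-\Delta)^kZ=\sigma Z$ in $\overline B$. If $Z=O(r^4)$ at the origin and $Z$ vanishes to order $k-2$ at $r=1$, then $\sigma>\lambda_*$.
\end{lemma}

\begin{proof}
We use the two factorisations $P(\zeta)=A(-\zeta)A(\zeta)=R(\zeta)\prod_{j=3}^k(\mu_j-\zeta)$, where
$$A(\zeta):=(\zeta+\mu)\prod_{j=2}^k(\zeta-\mu_j),\qquad R(\zeta):=(\zeta-\mu)(\zeta-\mu-2)\prod_{j=1}^k(\zeta+\mu_j).$$
Let $z$ be the transform of $Z$. Together with its derivatives, it is $O(e^{(\mu+4)t})$. On $(-\infty,0]$ we define
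$$y:=\prod_{j=3}^k(\mu_j-\partial_t)z\quad\text{and}\quad\chi:=e^{-2t}y.$$
Then $R(\partial_t)y=\sigma e^{2kt}z$, so $\chi\not\equiv0$. Let $\psi$ be the solution of $A(\partial_t)\psi=\chi$ that vanishes to order $k$ at $0$. Since $\chi=O(e^{(\mu+2)t})$, variation of constants gives $\psi=ae^{-\mu t}+o(e^{\mu t})$ at $-\infty$ for some $a\in\R$, and this can be differentiated. The lemma follows from the next two steps.

\begin{step}\label{st41}
We have $\int_{-\infty}^0\chi^2\,dt<\sigma\int_{-\infty}^0e^{2kt}\psi^2\,dt$.
\end{step}

We extend $z$, $y$, $\chi$ and $\psi$ by zero to $t>0$. By the orders of vanishing of $z$ and $\psi$, the relations defining $y$ and $\psi$ hold in distributions on $\R$.

Let $Y$ be obtained from $\sigma e^{2kt}z$ by applying $h\mapsto\int_{-\infty}^te^{\nu(t-\tau)}h(\tau)\,d\tau$ once for each root $\nu$ of $R$. Then $R(\partial_t)Y=\sigma e^{2kt}z$ on $\R$. The roots of $R$ are simple, and the largest is $\mu+2$. On $(-\infty,0)$, the function $Y-y$ lies in the kernel of $R(\partial_t)$ and is $o(e^{(\mu+2)t})$. Hence $Y=y$ there. At $+\infty$ we have $Y=O(e^{(\mu+2)t})$. Since $\mu<k$, the function $e^{-(k+2)t}Y$ decays exponentially at both ends.

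Let $F(\xi)$ be the unitary Fourier transform of $e^{kt}\chi=e^{(k-2)t}y$, and let $\omega:=k+{\rm i}\xi$. The Fourier transforms of $e^{-(k+2)t}Y$ and $e^{kt}\psi$ have moduli $\sigma|F|/M_1$ and $|F|/\sqrt{M_2}$, respectively, where
\begin{align*}
M_1&:=|R(\omega+2)|\prod_{j=3}^k|\omega+\mu_j-2|=|\omega-\mu|\,|\omega-\mu+2|\,|\omega+\mu_k|\,|\omega+\mu_k+2|\prod_{j=2}^{k-1}|\omega+\mu_j|^2,\\
M_2&:=|A(-k+{\rm i}\xi)|^2=|\omega-\mu|^2\,|\omega+\mu_k|^2\prod_{j=2}^{k-1}|\omega+\mu_j|^2 .
\end{align*}
As $k>\mu$, we have $M_1>M_2$ for every $\xi$. By Plancherel's theorem,
$$\int\chi^2=\int\big(e^{-(k+2)t}Y\big)\big(e^{kt}\chi\big)\leq\sigma\int\frac{|F|^2}{M_1}<\sigma\int\frac{|F|^2}{M_2}=\sigma\int e^{2kt}\psi^2 .$$

\begin{step}\label{st42}
We have $\int_{-\infty}^0\chi^2\,dt\geq\lambda_*\int_{-\infty}^0e^{2kt}\psi^2\,dt$.
\end{step}

Let $g$ be the transform of $G_{\lambda_*}$ and let $\varphi:=\psi-ag\in H^k_0(-\infty,0)$. Consider the form
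$$E(\psi_1,\psi_2):=\int_{-\infty}^0\big(A(\partial_t)\psi_1\,A(\partial_t)\psi_2-\lambda_*e^{2kt}\psi_1\psi_2\big)\,dt .$$
Since $m(\lambda_*)=0$ and $A(-\mu)=0$, \eqref{gexp} shows that $A(\partial_t)g$ and its derivatives are $o(e^{\mu t})$. The functions $g$ and $\varphi$ vanish to order $k$ at $0$, and they are $O(e^{-\mu t})$ with their derivatives. We can therefore integrate by parts with no boundary terms, and $Pg=\lambda_*e^{2kt}g$ gives $E(g,g)=E(g,\varphi)=0$. By \eqref{Poinc},
$$E(\psi,\psi)=E(\varphi,\varphi)=\|\varphi\|_P^2-\lambda_*\int e^{2kt}\varphi^2\geq0 .$$
This proves Step~\ref{st42}, and hence the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{comp}}
By \eqref{inv}, for every $\sigma\geq0$ there is a unique radial solution $W_\sigma$ of $(-\Delta)^kW=\sigma W$ with $W(0)=1$ that vanishes to order $k-1$ at $r=1$. It is smooth in $(\sigma,r)$, and $W_0=(1-r^2)^{k-1}$. For $\rho\in(0,1]$, we set
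$$w_\rho(r):=W_{\lambda\rho^{2k}}(r/\rho)\quad\text{and}\quad b(\rho):=(-1)^{k-1}w_\rho^{(k-1)}(\rho).$$
Then $w_\rho$ spans the radial solutions of $L_\lambda w=0$ in $B_\rho$ that vanish to order $k-1$ at $r=\rho$.

\begin{step}\label{st43}
For $0\leq r<\rho\leq1$, we have $w_\rho(r)>0$, $b(\rho)>0$ and $\partial_\rho w_\rho(r)\geq0$.
\end{step}

The quotient $W_\sigma/(1-r^2)^{k-1}$ is continuous for $\sigma\geq0$ and $r\in[0,1]$. It equals $1$ when $\sigma=0$ or $r=0$. At the first $\sigma$ for which it has a zero, either $W_\sigma$ has a multiple node or $W_\sigma$ is a Dirichlet eigenfunction. Lemma~\ref{lem:U} excludes the former, so $\sigma\geq\lambda_1$. This proves the first two inequalities.

If $k=1$, then $w_\rho$ does not depend on $\rho$. Let $k\geq2$. With $\sigma=\lambda\rho^{2k}$, we have
$$\rho\,\partial_\rho w_\rho(r)=Z_\sigma(r/\rho),\quad\text{where }Z_\sigma:=2k\sigma\,\partial_\sigma W_\sigma-rW_\sigma'.$$
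The function $Z_\sigma$ solves $(-\Delta)^kZ=\sigma Z$ with $Z(0)=0$. It vanishes to order $k-2$ at $r=1$, and $Z_\sigma^{(k-2)}(1)=-W_\sigma^{(k-1)}(1)\neq0$ for $\sigma<\lambda_1$. The quotient $Z_\sigma/(r^2(1-r^2)^{k-2})$ is continuous on $[0,\lambda_*]\times[0,1]$ and equals $2(k-1)$ when $\sigma=0$.

Suppose that this quotient has a zero $r_0$ for a first value $\sigma\in(0,\lambda_*]$. We have just seen that $r_0\neq1$, and Lemma~\ref{lem:F} gives $r_0\neq0$. So $r_0$ is a multiple node of $Z_\sigma$. However, the transform $z$ of $Z_\sigma$ satisfies $k-2\leq\cN_z\leq k-1$ by Lemma~\ref{lem:N}(b), (c) and \eqref{reg}. By parity $\cN_z$ is constant, contrary to Lemma~\ref{lem:N}(a). Hence $Z_\sigma\geq0$ for all $\sigma\leq\lambda_*$.

\begin{step}\label{st44}
Conclusion by variation of the radius.
\end{step}

Let $\psi$ be $u$ or $G_\lambda$. The smooth radial solutions of $L_\lambda\phi=0$ form a space of dimension $k$. Since $\lambda\rho^{2k}<\lambda_1$, each is determined by its Dirichlet data at $r=\rho$. So there is exactly one such $\phi$ for which $\psi_\rho:=\psi+\phi$ vanishes to order $k$ at $r=\rho$. It is $C^1$ in $\rho\in(0,1]$, and $\psi_1=\psi$.

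We differentiate $\psi_\rho^{(j)}(\rho)=0$ in $\rho$ for $j<k$. This shows that $\partial_\rho\psi_\rho$ vanishes to order $k-1$ at $r=\r ho$, where its derivative of order $k-1$ is $-\psi_\rho^{(k)}(\rho)$. Together with \eqref{Green}, this gives
\begin{equation}\label{Had}
\partial_\rho\psi_\rho=\frac{(-1)^k\psi_\rho^{(k)}(\rho)}{b(\rho)}\,w_\rho,\qquad(-1)^k\psi_\rho^{(k)}(\rho)=\frac{\Theta_\psi(\rho)}{|\partial B_\rho|\,b(\rho)},
\end{equation}
where $\Theta_u(\rho):=\int_{B_\rho}w_\rho L_\lambda u$ and $\Theta_{G_\lambda}\equiv d$. As $\psi_r(r)=0$, integration in $\rho$ yields
$$\psi(r)=\int_r^1\frac{w_\rho(r)}{|\partial B_\rho|\,b(\rho)^2}\,\Theta_\psi(\rho)\,d\rho .$$
By Step~\ref{st43}, the kernel is positive and $\Theta_u$ is positive and strictly increasing. Hence $0<u<d^{-1}\Theta_u(1)\,G_\lambda$ on $(0,1)$. Finally, $d^{-1}\Theta_u(1)=\theta$ by \eqref{Had} at $\rho=1$. \qed

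\subsection{Proof of Theorem~\ref{Th1}}
{\em Non-existence.} Suppose that $u$ is a positive radial solution with $0<\lambda\leq\lambda_*$. Then $L_\lambda u=u^p>0$ and $m(\lambda)\leq0$. From \eqref{Poh}, Proposition~\ref{comp} and \eqref{PohG}, we get
$$u^{(k)}(1)^2<2k\lambda\,\theta^2\int_0^1G_\lambda^2\,r^{n-1}dr\leq\theta^2\,G_\lambda^{(k)}(1)^2=u^{(k)}(1)^2,$$
which is absurd. With Proposition~\ref{red} and the remark after \eqref{Poh}, this proves (i). Testing \eqref{Eq0} with $\phi_1>0$ shows that a positive solution also requires $\lambda<\lambda_1$.

\smallskip\noindent{\em Existence.} Let $\lambda_*<\lambda<\lambda_1$. Let $K_\lambda>0$ be the infimum of $\langle L_\lambda u,u\rangle/\|u\|_{p+1}^2$ over the non-zero radial $u\in H^k_0(B)$. The Dirichlet inverse $\cG_\lambda=\sum_{j\geq0}\lambda^j\cG_0^{j+1}$ of $L_\lambda$ has a positive kernel. H\"older's inequality gives
\begin{equation}\label{dual}
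\langle f,\cG_\lambda f\rangle\leq K_\lambda^{-1}\|f\|_{(p+1)/p}^2\quad\text{for radial }f.
\end{equation}
The kernel of $\cG_\lambda$ is $d^{-1}\big(|x-y|^{2k-n}+h_\lambda(x,y)\big)$, where $h_\lambda(\cdot,y)$ is constructed as in Sect.~\ref{S3} with pole $y$. The map $y\mapsto|\cdot-y|^{2k-n}\in L^2(B)$ is continuous. Hence $h_\lambda$ is continuous on $B\times B$, and $h_\lambda(0,0)=m(\lambda)>0$.

We take $f=U_\eta^p$ on $B_{1/2}$ and $f=0$ elsewhere. Since $U_\eta=d^{-1}|x|^{2k-n}*U_\eta^p$, we find as $\eta\to0$ that
$$\langle f,\cG_\lambda f\rangle\geq\|U_1\|_{p+1}^{p+1}-O(\eta^n)+d^{-1}\big(m(\lambda)+o(1)\big)\,\eta^{n-2k}\Big(\int_{\R^n}U_1^p\Big)^2>\|U_1\|_{p+1}^{p+1}.$$
As $\|f\|_{(p+1)/p}\leq\|U_1\|_{p+1}^p$, \eqref{dual} gives $K_\lambda<\|U_1\|_{p+1}^{p-1}=K_0$.

Let $u_i\rightharpoonup u$ be a minimising sequence with $\|u_i\|_{p+1}=1$ and $\|u_i-u\|_{p+1}\to\ell$. By the Brezis--Lieb lemma,
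$$\|u\|_{p+1}^{p+1}+\ell^{p+1}=1,\quad\text{while}\quad K_\lambda\geq K_\lambda\|u\|_{p+1}^2+K_0\ell^2.$$
Thus $\ell=0$, and $u$ is a minimiser. After multiplication by a constant, $u$ solves \eqref{Eq0}, and $f=|u|^{p-1}u$ gives equality in \eqref{dual}. If $f$ changed sign, then $|f|$ would violate \eqref{dual}. So $u=\cG_\lambda f$ or its negative is a positive radial solution. \qed

\section{Sign-changing solutions}\label{S5}

Here we prove Theorem~\ref{Th2}. We consider non-trivial radial solutions $u_i$ of \eqref{Eq0} with parameters $\lambda^i\in(0,\Lambda]$, transforms $v_i$ and Pohozaev functions $\cH_i$. We pass to subsequences without comment.

If $s_i\to-\infty$, then by Proposition~\ref{unif} the functions $v_i(\cdot+s_i)$ converge in $C^{2k}_{\rm loc}(\R)$ to a solution of $P\Phi=|\Phi|^{p-1}\Phi$ with $\vec\Phi$ bounded. We call $\Phi$ the {\em profile at $s_i$}. Let $\cB(t):=c_{n,k}(2\cosh t)^{-\mu}$ be the transform of $U_1$. A {\em bump} is a translate of $\cB$ or of $-\cB$.

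\subsection{Bumps and necks}

\begin{lemma}\label{lem:neck}
There are $C,\delta>0$, depending only on $n$ and $k$, with $\delta^{p-1}+\delta<c_0$ and the following property. If $v$ solves the equation in \eqref{EF} on $[a,b]$, with $|\vec v|\leq\delta$ and $0\leq\lambda e^{2kb}\leq\delta$, then
\begin{equation}\label{neck}
|\vec v(t)|\leq Ce_\mu(t)\ \text{ on }[a,b],\quad\text{where }e_\nu(t):=e^{-\nu(t-a)}+e^{\nu(t-b)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $q:=\lambda e^{2kt}+|v|^{p-1}$ and write $\vec v=\sum_jx_j\,(1,\nu_j,\dots,\nu_j^{2k-1})$. Then
\begin{equation}\label{diag}
x_j'=\nu_jx_j+O(q|v|).
\end{equation}
We integrate from $a$ if $\nu_j<0$, and from $b$ if $\nu_j>0$. This gives
$$|\vec v(t)|\leq C\delta e_\mu(t)+C\int_a^be^{-\mu|t-\tau|}q(\tau)|\vec v(\tau)|\,d\tau .$$
Since $q\leq\delta^{p-1}+\delta$ is small, the integral can be absorbed in the norm $\sup|\vec v|/e_{\mu/2}$. So $|\vec v|\leq C\delta e_{\mu/2}$, and therefore $\int_a^bq\leq C(\delta^{p-1}+\delta)$. As $e^{-\mu|t-\tau|}e_\mu(\tau)\leq e_\mu(t)$, the integral can now be absorbed in the norm $\sup|\vec v|/e_\mu$.
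\end{proof}

We also use \eqref{neck} on half-lines, by letting $a\to-\infty$ or, when $\lambda=0$, $b\to+\infty$.

\begin{lemma}\label{lem:prof}
A non-zero profile $\Phi$ with $|\vec\Phi|\leq\delta$ near $-\infty$ is a bump.
\end{lemma}

\begin{proof}
By \eqref{neck}, $\vec\Phi$ decays exponentially at $-\infty$. By Levinson's theorem (see the Appendix), $\vec\Phi=\beta e^{\mu t}(1,\mu,\dots,\mu^{2k-1})+o(e^{\mu t})$ for some $\beta\in\R$. Let $\Psi$ be the bump with the same coefficient $\beta$, or $\Psi=0$ if $\beta=0$.

Suppose that $w:=\Phi-\Psi\not\equiv0$. Then $Pw=qw$ with $q=p\int_0^1|\Psi+\vartheta w|^{p-1}d\vartheta$, and $\vec w=o(e^{\mu t})$ at $-\infty$. Lemma~\ref{lem:N}(c) gives $\cN_w\leq k-1$. On the other hand $\cN_\Phi\equiv k$, because $\cN_{v_i}\equiv k$ by Lemma~\ref{lem:U} and strict signs persist under small perturbations.

If $\vec\Phi\to0$ at $+\infty$, then the decay is exponential by \eqref{neck}, and Lemma~\ref{lem:N}(d) gives $\cN_w\geq k$. Otherwise, for some $t_l\to+\infty$, the translates $\Phi(\cdot+t_l)$ and $w(\cdot+t_l)$ converge to the same non-zero solution $\Phi_\infty$. At a point where $\cN_{\Phi_\infty}$ is defined, it is then both equal to $k$ and at most $k-1$. Both cases are impossible, so $\Phi=\Psi$.
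\end{proof}

\begin{lemma}\label{lem:int}
Assume that $v_i$ satisfies the hypotheses of Lemma~\ref{lem:neck} on $[a_i,b_i]$, where $L_i:=b_i-a_i\to\infty$. Let $\tau_i$ be the midpoint. Then $\cH_i(\tau_i)\leq Ce^{-\mu L_i}$. If moreover $b_i\to-\infty$ and the profiles at $a_i$ and $b_i$ are bumps, then they have opposite signs and $e^{\mu L_i}\cH_i(\tau_i)$ has a positive limit.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{neck} and the definition of $\cH$. For the second, let the profile at $a_i$ behave like $\alpha e^{-\mu t}$ at $+\infty$, and let the profile at $b_i$ behave like $\beta e^{\mu t}$ at $-\infty$. Then $\alpha\beta\neq0$.

Since $\mu(p-1)=2k$, \eqref{neck} gives $q\leq Ce_{2k}$. By \eqref{diag}, the derivative of $e^{\mu(t-a_i)}x_{k+1}(t)$ is $O(e^{-2k(t-a_i)})$ on $[a_i,\tau_i]$. Hence $e^{\mu L_i/2}x_{k+1}(\tau_i)\to\alpha$. In the same way, $e^{\mu L_i/2}x_k(\tau_i)\to\beta$. For the other indices $|\nu_j|\geq\mu+2$, so
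$$e^{\mu L_i/2}|x_j(\tau_i)|\leq Ce^{-L_i}+C\int_{a_i}^{b_i}e^{-2|\tau-\tau_i|}q(\tau)\,d\tau\to0 .$$
By \eqref{kappa}, $e^{\mu L_i}\cH_i(\tau_i)\to-\kappa\alpha\beta$. Since $\cH_i>0$ by \eqref{H}, we get $\alpha\beta<0$.
\end{proof}

\subsection{Proof of Theorem~\ref{Th2}(i)}
Here $k\leq\mu\leq2k$. Suppose that $\lambda^i\to0$ and that every $u_i$ changes sign. We put $q_i:=\lambda^ie^{2kt}+|v_i|^{p-1}$.

\begin{step}\label{st51}
We have $\vec v_i\to0$ locally uniformly on $(-\infty,0]$.
\end{step}

By \eqref{H} and Proposition~\ref{unif}, $v_i^{(k)}(0)\to0$. A non-zero limit $v$ would thus vanish to order $k+1$ at $0$, while $\cN_v\equiv k$ as in the proof of Lemma~\ref{lem:prof}. This contradicts Lemma~\ref{lem:N}(b).

\begin{step}\label{st52}
There are $s_i\to-\infty$ and a bump $\Phi$ such that $v_i-\Phi(\cdot-s_i)\to0$ uniformly on $(-\infty,0]$.
\end{step}

From $c_0\int v_i^2\leq\|v_i\|_P^2=\int q_iv_i^2$, we get $\max|v_i|>\delta$ for large $i$. Let $s_i$ be the first point where $|\vec v_i|=\delta$. Then $s_i\to-\infty$ by Step~\ref{st51}, and the profile $\Phi$ at $s_i$ is a bump by Lemma~\ref{lem:prof}. Fix $t_*>0$ with $|\vec\Phi|<\delta$ on $[t_*,\infty)$, and let $a_i:=s_i+t_*$.

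Suppose that $|\vec v_i|$ returns to $\delta$ at a first point $b_i>a_i$. Then $L_i=b_i-a_i\to\infty$. Also $b_i\to-\infty$ by Step~\ref{st51}, and the profile at $b_i$ is a bump by Lemma~\ref{lem:prof}. Using Lemma~\ref{lem:int}, \eqref{H}, \eqref{neck}, Proposition~\ref{unif} and $a_i\leq-L_i$, we obtain
$$e^{-\mu L_i}\leq C\cH_i(\tau_i)\leq C\lambda^ie^{-2kL_i}\Big(1+\int_0^{L_i/2}e^{2(k-\mu)\tau}d\tau\Big).$$
For $k<\mu\leq2k$ the bracket is bounded, and for $\mu=k$ it is $O(L_i)$. Either way, this contradicts $\lambda^i\to0$.

Hence $|\vec v_i|\leq\delta$ outside $[s_i,a_i]$. By \eqref{neck}, $v_i$ is uniformly small far from both $s_i$ and $0$. With Step~\ref{st51} and the convergence near $s_i$, this proves Step~\ref{st52}.

\begin{step}
Conclusion.
\end{step}

On $\R$, the operator $P^{-1}$ has a positive kernel, namely the convolution of the functions $e^{-\mu_j|t|}/(2\mu_j)$. The compact self-adjoint operator $|\Phi|^{(p-1)/2}P^{-1}|\Phi|^{(p-1)/2}$ on $L^2(\R)$ has the positive eigenfunction $|\Phi|^{(p+1)/2}$ with eigenvalue $1$. This eigenvalue is therefore the largest, and it is simple. So there are $\vartheta<1$ and a hyperplane of $H^k(\R)$ on which $\int|\Phi|^{p-1}\varphi^2\leq\vartheta\|\varphi\|_P^2$.

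By Step~\ref{st52}, for large $i$ we have $\int q_i\varphi^2<\|\varphi\|_P^2$ for all $\varphi\neq0$ in a subspace of $H^k_0(-\infty,0)$ of codimension at most one. But $u_i$ is a sign-changing eigenfunction with eigenvalue $1$ for the weight $\lambda^i+|u_i|^{p-1}$. By Lemma~\ref{lem:eig}, the second eigenvalue for this weight is at most $1$. Thus $\|\varphi\|_P^2\leq\int q_i\varphi^2$ on a two-dimensional subspace, a contradiction. \qed

\subsection{Proof of Theorem~\ref{Th2}(ii)}
Now $\mu>2k$, and each bump forces another one, as in \cite[Sect.~5]{CRV}.

\begin{proposition}\label{casc}
Let $n>6k$. If $\lambda^i\to\lambda>0$ and $\|u_i\|_\infty\to\infty$, then the number of nodes of $u_i$ is unbounded.
\end{proposition}

\begin{proof}
Fix $t_0<0$ with $\Lambda e^{2kt_0}\leq\delta$. Let $s_i$ be the first point of $(-\infty,t_0]$ where $|\vec v_i|=\delta$, or $t_0$ if there is none. By \eqref{neck} and Proposition~\ref{unif}, $\|u_i\|_\infty\leq Ce^{-\mu s_i}$. Hence $s_i\to-\infty$, and the profile at $s_i$ is a bump by Lemma~\ref{lem:prof}.

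Now let $s_i\to-\infty$ be any sequence whose profile $\Phi$ is a bump. Define $a_i=s_i+t_*$ as in Step~\ref{st52}. Let $b_i$ be the first point of $[a_i,t_0]$ where $|\vec v_i|=\delta$, or $t_0$ if there is none. Then $b_i-a_i\to\infty$. The bump contributes at least $ce^{2ka_i}$ to the right-hand side of \eqref{H}, with $c>0$. So Lemma~\ref{lem:int} gives
$$ce^{2ka_i}\leq\cH_i(\tau_i)\leq Ce^{-\mu(b_i-a_i)},\quad\text{whence}\quad b_i\leq\Big(1-\frac{2k}{\mu}\Big)a_i+C\to-\infty .$$
In particular $|\vec v_i(b_i)|=\delta$. By Lemmas~\ref{lem:prof} and \ref{lem:int}, the profile at $b_i$ is a bump whose sign is opposite to that of $\Phi$. Thus $v_i$ has a zero in $(s_i,b_i)$ for large $i$. We can restart from $b_i$ and repeat the argument any finite number of times.
\end{proof}

Let $u$ be a radial solution with $N$ nodes. We know that $\lambda>0$. In the notation of Lemma~\ref{lem:eig}, the min-max principle gives
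$$1=\sigma_{N+1}(\lambda+|u|^{p-1})<\sigma_{N+1}(\lambda)=\lambda_{N+1}/\lambda .$$
So the condition $0<\lambda<\lambda_{N+1}$ is necessary.

For the converse, we write \eqref{Eq0} as $u=\lambda\cG_0u+\cG_0(|u|^{p-1}u)$ in the space $X$ of radial $C^k(\overline B)$ functions that vanish to order $k$ at $r=1$. Let $\mathcal S\subset\R\times X$ be the closure of the set of non-trivial solutions. The eigenvalue $\lambda_{N+1}$ is simple. By Rabinowitz's theorem \cite{Ra}, $\mathcal S$ has a component $\mathcal C$ through $(\lambda_{N+1},0)$ that is either unbounded or contains $(\lambda_j,0)$ for some $j\neq N+1$.

We assign the number $j-1$ to $(\lambda_j,0)$, and to a non-trivial solution its number of nodes. By Lemmas~\ref{lem:U} and \ref{lem:eig}, this number is locally constant on $\mathcal S$. Indeed, near $(\lambda_j,0)$ the function $u/\|u\|_X$ is close in $X$ to a $j$-th eigenfunction. Hence $\mathcal C$ is unbounded, and all its points other than $(\lambda_{N+1},0)$ are solutions with $N$ nodes.

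The projection of $\mathcal C$ to the $\lambda$-axis is an interval in $(0,\lambda_{N+1}]$ that contains $\lambda_{N+1}$. If it stayed away from $0$, then Proposition~\ref{casc} would bound $\mathcal C$ in $L^\infty$, and hence in $X$. So the projection is all of $(0,\lambda_{N+1}]$. \qed

\section{Appendix}

The two results proved here are classical on compact intervals (see \cite{El,GK,MS}). We include the proofs because the origin is a singular endpoint.

We use Levinson's theorem \cite[Ch.~3, Sect.~8]{CoL} in the following form. If $q$ is continuous and integrable near $-\infty$ (or $+\infty$), then $Pw=qw$ has a basis of solutions with $e^{-\nu_jt}\vec w_j\to(1,\nu_j,\dots,\nu_j^{2k-1})$ at that end. In particular, a non-trivial solution has no zero near that end.

\begin{proof}[Proof of Lemma~\ref{lem:N}]
Put $y_j:=D_jw$. Then $y_{2k}$ has the sign of $(-1)^ky_0$, which gives the parity of $\cN_w$. Moreover,
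\begin{equation}\label{cyc}
(e^{-\nu_{j+1}t}y_j)'=e^{-\nu_{j+1}t}y_{j+1}\quad\text{for }0\leq j<2k .
\end{equation}
The number $\cN_w$ counts the negative products $y_jy_{j+1}$ with $0\leq j<2k$. Since $y_0$ and $y_{2k}$ have the same zeros, we regard the indices as cyclic.

Fix a point $\tau$. By uniqueness for linear equations, some $y_j(\tau)$ is non-zero. If $y_j(\tau)=0$ and $y_{j+1}$ has no zero in a punctured neighbourhood of $\tau$, then by \eqref{cyc} the product $y_jy_{j+1}$ has the sign of $t-\tau$ there. Going backwards around the cycle, we see that all zeros are isolated, and that
$$y_j(\tau)=0\ \text{ implies }\ (t-\tau)\,y_j(t)\,y_{j+1}(t)>0\ \text{ for }t\neq\tau\text{ near }\tau.$$

Consider a maximal cyclic block of $l$ consecutive terms that vanish at $\tau$. As $t$ crosses $\tau$, the $l$ products that start in the block turn from negative to positive. Only the product just before the block can turn negative. So the block lowers $\cN_w$ by at least $l-1$. Products that do not meet any block keep their sign. This proves (a). In the situation of (b), the first $l$ products are negative just before $\tau$, so (b) follows from (a).

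For (c), $y_{2k}$ has a constant sign near $-\infty$, and $y_{j-1}(t)=\int_{-\infty}^te^{\nu_j(t-\tau)}y_j\,d\tau$ for $j>l$. Thus $y_l,\dots,y_{2k}$ have the same sign near $-\infty$, and (a) applies.

For (d), $y_{2k}$ has no zero near $+\infty$. By Rolle's theorem, neither has any $y_j$. For $j\leq k$ we have $\nu_j>0$, so $y_{j-1}(t)=-\int_t^\infty e^{\nu_j(t-\tau)}y_j\,d\tau$. Thus $y_0,\dots,y_k$ alternate in sign near $+\infty$, and (a) applies again.
\end{proof}

\begin{lemma}\label{lem:eig}
Let $V\in C(\overline B)$ be radial and positive. The radial Dirichlet eigenvalues $\sigma_1(V)<\sigma_2(V)<\dots$ of $(-\Delta)^k\phi=\sigma V\phi$ are simple, and the $j$-th eigenfunction $\phi_j$ has exactly $j-1$ nodes.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:U}, no eigenfunction vanishes at $0$, so the eigenvalues are simple. By the same lemma, $\phi_j$ has a finite number $N_j$ of nodes, all simple, and so does every function close to $\phi_j$ in $X$.

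Let $S(\psi)$ be the number of sign changes of $\psi$ in $(0,1)$, and let $\mathcal L:=V^{-1}(-\Delta)^k$. Let $\psi\in X\cap C^{2k}(\overline B)$ have transform $w$. The function $e^{-\nu_{j+1}t}D_jw$ vanishes at $0$ if $j<k$, and at $-\infty$ if $j\geq k$. So \eqref{cyc} and the mean value theorem give $S(\mathcal L\psi)\geq S(\psi)$.

Let $\psi\not\equiv0$ be continuous and radial, and let $\phi_a$ be the first eigenfunction that appears in its expansion. The normalised iterates $\mathcal L^{-l}\psi$ tend in $L^2$ to a non-zero multiple of $\phi_a$, so $N_a\leq S(\psi)$. If the expansion is finite and ends with $\phi_b$, then the normalised iterates $\mathcal L^l\psi$ converge in $X$, and we get $S(\psi)\leq N_b$. Taking $\psi=\phi_a+\phi_b$ shows that $N_j$ is non-decreasing in $j$.

By linear independence, some combination of $\phi_1,\dots,\phi_j$ takes alternating signs at $j$ points. Hence $N_j\geq j-1$. Some non-zero polynomial in $r^2$ of degree less than $j$ is orthogonal to $V\phi_1,\dots,V\phi_{j-1}$. Hence $N_j\leq j-1$.
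\end{proof}

\end{document}
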